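\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\mathcal}
\newcommand{\fm}{\mathfrak m}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{ppn}[lem]{Proposition}

\title{Soliton Resolution at All Times for Wave Maps\\ into the Two--Sphere without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove soliton resolution for wave maps from $\R\times\R^2$ into the round two--sphere whose data are smooth and constant outside a compact set. No symmetry is assumed, the energy is arbitrary, and the solution may be global or blow up. Up to an error that vanishes in energy, the solution is a sum of radiation and finitely many travelling harmonic maps at \emph{every} time close to the end of its life, and not only along a well chosen sequence. The main step is a rigidity theorem which excludes collisions of solitons that arrive and leave at rest without radiating.
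\end{abstract}

\maketitle

\section{Introduction}

Consider the wave maps equation
\begin{align}\label{wm}
\p_t^2\phi-\Delta\phi=(|\nabla\phi|^2-|\p_t\phi|^2)\phi,\qquad (t,x)\in\R\times\R^2,
\end{align}
for $\phi$ with values in $\Sp^2\subset\R^3$. We write $\p\phi=(\p_t\phi,\nabla\phi)$. A solution is \emph{classical} if it is smooth and $\p\phi(t)$ has compact support, and $T_+$ denotes its maximal forward time of existence. The energy
$$E(\phi)=\frac12\int_{\R^2}|\p\phi(t)|^2\,dx$$
is conserved and is invariant under $\phi\mapsto\phi(\lambda t,\lambda x)$, so \eqref{wm} is energy--critical.

The stationary solutions of finite energy are the harmonic maps $\omega:\R^2\to\Sp^2$. They are the rational functions of $x_1+ix_2$ or of $x_1-ix_2$, and $E(\omega)=4\pi|\deg\omega|$. A \emph{soliton} is the Lorentz transform $\omega_\ell$, with velocity $|\ell|<1$, of a nonconstant harmonic map. Its energy is $4\pi|\deg\omega|\gamma_\ell$, where $\gamma_\ell=(1-|\ell|^2)^{-1/2}$. We set
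$$[\omega_\ell]_{y,\lambda}(x)=\frac1\lambda(\p\omega_\ell)\Big(0,\frac{x-y}\lambda\Big).$$
A \emph{frame} is a sequence $(x_n,\lambda_n)$ in $\R^2\times(0,\infty)$. Two frames are \emph{orthogonal} if $\lambda_n/\lambda_n'+\lambda_n'/\lambda_n+|x_n-x_n'|/\lambda_n\to\infty$.

Solutions can blow up by concentrating one soliton \cite{kst,rr} or several \cite{jkr}. The soliton resolution conjecture asserts that solitons and radiation account for the whole solution as $t\to T_+$. Under symmetry it was proved in two stages. Decompositions along one sequence of times came first: see C\^ote \cite{cote} and Jia and Kenig \cite{jk} for equivariant wave maps, and Rodriguez \cite{rod} for the radial focusing energy--critical wave equation in odd dimensions $N\geq5$. The passage from one sequence to all times, left open in \cite{rod}, requires ruling out an infinite succession of collisions. This was achieved by Duyckaerts, Kenig and Merle \cite{dkm}, by the same authors with Martel \cite{dkmm}, and by Jendrej and Lawrie \cite{jl1,jl2}.

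Without symmetry, Duyckaerts, Jia, Kenig and Merle \cite{djkm1} obtained the decomposition along a sequence of times for the focusing equation. For \eqref{wm}, Sterbenz and Tataru \cite{st1,st2} proved that a solution which does not disperse bubbles off a soliton. Grinis \cite{grinis} showed that along a sequence of times solitons carry all the energy strictly inside the light cone. A complete decomposition was obtained in \cite{djkm2} for blow--up solutions with energy slightly above $4\pi$. The introduction of \cite{col} gives a recent account of the subject.

In this paper we prove the decomposition for all times, with no assumption of symmetry or size. We treat blow--up and global solutions separately.

\begin{thm}[Blow--up solutions]\label{thm1}
Let $\phi$ be a classical solution of \eqref{wm} with $T_+<\infty$. There exist finite energy data $(v_0,v_1)$, a finite set $\cl S\subset\R^2$ and integers $k_a\geq1$, $a\in\cl S$, with the following property. Every sequence $t_n\to T_+$ has a subsequence for which there are $J\geq1$, solitons $\omega^j_{\ell_j}$, points $a_j\in\cl S$ and pairwise orthogonal frames $(x_{j,n},\lambda_{j,n})$ such that
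$$\frac{\lambda_{j,n}}{T_+-t_n}\to0,\qquad \frac{a_j-x_{j,n}}{T_+-t_n}\to\ell_j,\qquad \sum_{j:\,a_j=a}|\deg\omega^j|=k_a,$$
and
$$\p\phi(t_n)=(v_1,\nabla v_0)+\sum_{j=1}^J[\omega^j_{\ell_j}]_{x_{j,n},\lambda_{j,n}}+o(1)\quad\text{in }L^2(\R^2).$$
\end{thm}

\begin{thm}[Global solutions]\label{thm2}
Let $\phi$ be a classical solution of \eqref{wm} with $T_+=\infty$. There exist an $\R^3$--valued finite energy solution $v_L$ of the linear wave equation and an integer $k\geq0$ with the following property. Every sequence $t_n\to\infty$ has a subsequence for which there are $J\geq0$, solitons $\omega^j_{\ell_j}$ and pairwise orthogonal frames $(x_{j,n},\lambda_{j,n})$ such that
$$\frac{\lambda_{j,n}}{t_n}\to0,\qquad \frac{x_{j,n}}{t_n}\to\ell_j,\qquad \sum_{j=1}^J|\deg\omega^j|=k,$$
and
$$\p\phi(t_n)=\p v_L(t_n)+\sum_{j=1}^J[\omega^j_{\ell_j}]_{x_{j,n},\lambda_{j,n}}+o(1)\quad\text{in }L^2(\R^2).$$
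\end{thm}

Since the sequence is arbitrary, the distance from the solution minus its radiation to the set of decoupled multi--solitons tends to zero as $t\to T_+$. This is the form of continuous in time resolution used for the harmonic map heat flow in \cite{jls}. The radiation and the sums of the $|\deg\omega^j|$ do not depend on the sequence. We do not claim this for $J$ or for the individual shapes and velocities. Shapes are known to depend on the sequence for some other targets \cite{em} and for the focusing equation \cite{chs}.

What gives all times is the following local result. It says that a sequence of wave maps which is stationary on average is close to a multi--soliton at each instant.

\begin{thm}\label{thm3}
Let $\phi_n$ be smooth wave maps on an open set $U\subset\R^{1+2}$ which converge weakly in $H^1_\loc$ to $\phi$. Assume that $(\p_t+\ell\cdot\nabla)\phi_n\to0$ in $L^2_\loc(U)$ for some $|\ell|<1$. Let $B$ be a disc with $\{t_0\}\times\overline B\subset U$, and let $t_n\to t_0$. Then along a subsequence there are solitons $\omega^1_\ell,\dots,\omega^J_\ell$ and pairwise orthogonal frames with $\lambda_{j,n}\to0$ such that
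$$\p\phi_n(t_n)=\p\phi(t_0)+\sum_{j=1}^J[\omega^j_\ell]_{x_{j,n},\lambda_{j,n}}+o(1)\quad\text{in }L^2(B).$$
\end{thm}

The paper is organized as follows. Section 2 collects the known results that we use and develops the compactness theory of weak limits of wave maps. Section 3 describes the solution at the self--similar scale and identifies the energy near the light cone. There, Lorentz transformations reduce the problem to the small data channel of energy of \cite{djkm2}.

Section 4 is the heart of the paper. If Theorem \ref{thm3} failed, rescaling would produce a collision in which all the energy arrives and leaves with zero velocity. The idea of reducing soliton resolution to the inelasticity of collisions comes from \cite{dkm,jl1}, but we use no modulation analysis. A Morawetz identity excludes the collision if the energy outside radius $R$ is $o(1/R)$. The difficulty is that a finite energy tail may decay arbitrarily slowly. We exclude slow tails by averaging over scales. This produces a dilation invariant linear wave and a defect measure, which would have to carry twice as much energy into the solitons as they possess. Section 5 completes the proofs of the theorems, and two estimates needed in Section 4 are proved in the appendices.

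\section{Preliminaries}

We write $z=(t,x)$, use polar coordinates $(r,\theta)$ for $x$, and call $\{r=0\}$ the axis. We set
$$\Box=\p^\alpha\p_\alpha=-\p_t^2+\Delta,\qquad Q=\p^\alpha\phi\cdot\p_\alpha\phi,\qquad S=t\p_t+x\cdot\nabla.$$
With $j_\alpha=\phi\times\p_\alpha\phi$, equation \eqref{wm} gives
\begin{align}\label{current}
\p^\alpha j_\alpha=0,\qquad \Box\phi=-Q\phi=j^\alpha\times\p_\alpha\phi.
\end{align}
We pass to subsequences without changing notation.

\subsection{Cauchy problem}
Smooth solutions are unique in domains of dependence, and classical solutions of small energy are global \cite{tao}. We truncate data by the averaging argument of Hardt and Lin \cite{hl}.

\begin{lem}\label{cut}
Let $(\phi_0,\phi_1)$ be smooth data, $c\in\R^3$, and let $0\leq\chi\leq1$ be smooth with $V=\{0<\chi<1\}$ bounded. There are smooth data which equal $(\phi_0,\phi_1)$ where $\chi=1$, equal $(\mathrm{const},0)$ where $\chi=0$, and whose energy on $V$ is at most $C\int_V|\nabla\phi_0|^2+|\phi_1|^2+|\nabla\chi|^2|\phi_0-c|^2$.
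\end{lem}
\begin{proof}
Let $f=\chi\phi_0+(1-\chi)c$. For $|a|<1/2$, let $\Pi_a$ be the projection onto $\Sp^2$ along rays from $a$. Almost every $a$ lies outside $f(\R^2)$, and then $(\Pi_a(f),D\Pi_a(f)\chi\phi_1)$ is smooth. Since $|D\Pi_a(y)|\lesssim|y-a|^{-1}$, the bound holds on average over $a$.
\end{proof}

The next statement combines Theorems 1.3 and 1.5 of \cite{st2} with the frequency envelope version of Theorem 1.3 of \cite{st1}.

\begin{ppn}\label{ST}
Let $\phi$ be a classical solution on $[t_0,T_+)$, $t_0>0$. At least one of the following holds.
\begin{enumerate}
\item There are $t_n\to T_+$, $x_n$ and $r_n=o(t_n)$, with $\limsup|x_n|/t_n<1$ if $T_+=\infty$, such that $\phi(t_n+r_nt,x_n+r_nx)$ converges in $H^1_\loc$ to a soliton.
\item $T_+=\infty$ and $\sup_{t\geq t_0}\|\p\phi(t,\cdot+h)-\p\phi(t)\|_{L^2}\to0$ as $h\to0$.
\end{enumerate}
\end{ppn}

The channel of energy inequality is Theorem 1.1 of \cite{djkm2}.

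\begin{ppn}\label{DJKM}
For each $\alpha\in(0,\pi/2)$ there is $\delta>0$ with the following property. Let $\psi$ be a classical solution with $E(\psi)<\delta$ such that, at $t=1$,
$$\|\p\psi\|_{L^2(|r-1|>\delta)}+\|r^{-1}\psi_\theta\|_{L^2}+\|\psi_t+\psi_r\|_{L^2}\leq\delta\|\p\psi\|_{L^2}.$$
Then for all $t\geq1$ the energy of $\psi(t)$ in $\{r>t-1+\cos\alpha\}$ is at least $E(\psi)\cos\alpha$.
\end{ppn}

\subsection{Conservation laws}
The stress--energy tensor has components
$$e=\tfrac12|\p\phi|^2,\qquad p_i=-\phi_t\cdot\p_i\phi,\qquad \sigma_{ij}=\p_i\phi\cdot\p_j\phi-\tfrac12\delta_{ij}Q.$$
They satisfy $\p_te+\dv p=0$, $\p_tp+\dv\sigma=0$ and $\operatorname{tr}\sigma=K:=|\phi_t|^2$. Since $|p|\leq e$, the flux of $(e,p)$ through a piece of a spacelike plane is at most its flux through the causally related part of any other spacelike plane. We refer to this as finite speed of propagation.

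For functions $g,f$ of $(t,r)$,
\begin{align}\label{mult}
\frac d{dt}\int ge-fp_r=\int g_te+(g_r-f_t)p_r-f_r\sigma_{rr}-\frac fr\sigma_{\theta\theta}.
\end{align}
Let $\Lambda=|\phi_t+\phi_r|^2$ and $A=r^{-2}|\phi_\theta|^2$. Then $e-p_r=\frac12(\Lambda+A)$, $\sigma_{rr}=e-A$ and $\sigma_{\theta\theta}=A-\frac12Q$. Taking $f=g$, vanishing near the axis, gives
\begin{align}\label{Lid}
\frac d{dt}\int g(e-p_r)=\int\tfrac12(g_t-g_r)\Lambda+\tfrac12(g_t+g_r)A-\frac gr\big(A-\tfrac12Q\big).
\end{align}
For $\tau\geq0$ put $\beta=r/(t+\tau)$ and $\gamma=(1-\beta^2)^{-1/2}$. The choice $(g,f)=\zeta(\beta)\gamma\,(1,\beta)$ gives a localized form of the Morawetz identity used in \cite{st2}:
\begin{multline}\label{mor}
\frac d{dt}\int\zeta\gamma(e-\beta p_r)=-\frac1{t+\tau}\int\zeta\gamma^3|\phi_t+\beta\phi_r|^2\\
+\frac1{4(t+\tau)}\int\zeta'\gamma\big((1-\beta)^2|\phi_t-\phi_r|^2-(1+\beta)^2\Lambda\big).
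\end{multline}
We call the first integral on the right the \emph{dissipation} and the second the \emph{cutoff term}. Finally, for any constant $c\in\R^3$,
\begin{align}\label{lag}
Q-\tfrac12\Box|\phi-c|^2=Q\,(\phi-c)\cdot\phi=-(\phi-c)\cdot(j^\alpha\times\p_\alpha\phi).
\end{align}

\subsection{Limit tensors}
Write $G[\phi]_{\alpha\beta}=\p_\alpha\phi\cdot\p_\beta\phi$. Let $\phi_n$ be smooth wave maps whose domains exhaust an open set $U$, and suppose that $\phi_n\rightharpoonup\phi$ in $H^1_\loc(U)$ and $G[\phi_n]\rightharpoonup G$ as measures. We call $G$ a \emph{limit tensor} and $G-G[\phi]\geq0$ its \emph{defect}. The densities $e,p,\sigma,Q,K,\Lambda,A$ are linear in $G$, so they are defined for any such tensor. We write $e[G]$, etc., when the tensor must be specified.

The conservation laws and $\p^\alpha j_\alpha=0$ pass to the limit. They also give equicontinuity in time. Thus $e=e_t\,dt$ and $p=p_t\,dt$, where from now on the subscript denotes a time slice. The slices are weakly continuous in $t$, and those of $\phi_n$ converge to them locally uniformly in $t$. By the equation, $\p\phi_n(t)\rightharpoonup\p\phi(t)$ for every $t$.

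Limit tensors are preserved by translations, dilations and Lorentz transformations, and, by a diagonal argument, under weak limits. We denote by $G^s$ the tensor generated by $\phi_n^s=\phi_n(e^s\,\cdot)$. If $X$ is timelike and a nonnegative tensor has $G(X,X)=0$, then $G(X,\cdot)=0$ and $Q[G]\approx e[G]$.

\subsection{Compensated compactness}
For a cube $C\subset\R^3$, let $b_C$ be the mean of $b$, and let $[b]_C^2$ be the supremum of $\rho^{-1}\int_{C'}|\p b|^2$ over subcubes $C'$, with $\rho$ the side of $C'$. This quantity controls the BMO seminorm. The div--curl lemma \cite{clms} and Hardy--BMO duality give, for $\chi\in C_c^\infty(C)$, bounded $b$ and divergence free $J$,
\begin{align}\label{dc}
\Big|\int\chi\,(b-b_C)\,J^a\p_af\Big|\lesssim_\chi[b]_C\|J\|_{L^2(C)}\|\p f\|_{L^2(C)}.
\end{align}
The constant is scale invariant. We use \eqref{dc} as in \cite{evans,fms}. Note that $[\phi]_C^2\lesssim\eps$ if $\phi$ has energy at most $\eps$ on each time slice of $C$.

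\begin{lem}\label{lin}
Let $B\subset\R^2$ be open and let $\phi_n$ be smooth wave maps near $\{0\}\times B$. Suppose that $\eps_n\to0$, that $\p\phi_n(0)=O(\eps_n)$ in $L^2_\loc(B)$, and that $X_n\phi_n=o(\eps_n)$ in $L^2_\loc$, where $X_n$ converges locally uniformly to a smooth timelike field $X$. Then a subsequence of $\p\phi_n(0)/\eps_n$ converges strongly in $L^2_\loc(B)$. Locally the limit is $\p w(0)$, where $\Box w=Xw=0$.
\end{lem}
\begin{proof}
On a small cube $C$ centered on $\{0\}\times B$, the functions $w_n=(\phi_n-(\phi_n)_C)/\eps_n$ converge weakly in $H^1$ to such a $w$. By \eqref{lag} and \eqref{dc}, $Q[w_n]\rightharpoonup\frac12\Box|w|^2=Q[w]$. The defect therefore has $Q=0$ and vanishes on $X$, so it is zero. Convergence of the energy on the slice $t=0$ gives the claim.
\end{proof}

\subsection{Profile decomposition}
Let $X=\p_t+\ell\cdot\nabla$, $|\ell|<1$, and $C_\rho(t,x)=(t-\rho,t+\rho)\times B(x,\rho)$. Suppose that $\phi_n\rightharpoonup\phi$ generate a limit tensor near $\{0\}\times\overline B$, where $B$ is a disc, and that for some $\rho_0>0$
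\begin{align}\label{morrey}
\sup_{x\in\overline B,\ 0<\rho<\rho_0}\ \frac1\rho\int_{C_\rho(0,x)}|X\phi_n|^2\to0.
\end{align}
In any frame with $x_n\in\overline B$ and $\lambda_n\to0$, the weak limits of $\phi_n(\lambda_nt,x_n+\lambda_nx)$ are annihilated by $X$ and satisfy $\p^\alpha j_\alpha=0$. Weakly harmonic maps on surfaces are smooth \cite{helein}, so these limits are constants or solitons. Orthogonal frames carry asymptotically disjoint energy, and each soliton costs at least $4\pi$. After extraction there is thus a finite maximal family of orthogonal frames with nonconstant limits $\omega_\ell^j$. Set
$$R_n=\p\phi_n(0)-\p\phi(0)-\sum_j[\omega^j_\ell]_{x_{j,n},\lambda_{j,n}}.$$
By maximality, $R_n\rightharpoonup0$ in every frame. Hence $|\p\phi_n(0)|^2$ is the sum of the squares of the terms of this decomposition, up to an error that tends weakly to zero as a measure in every frame.

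The following proposition is close to results in \cite{st2,grinis}, and Step 3 uses the idea of Lin and Rivi\`ere \cite{lr}. We include the proof because we need it for arbitrary sequences.

\begin{ppn}\label{struct}
Let $X$ be a constant timelike vector, or let $X=S$ on $\{r<t\}$. Let $G$ be a limit tensor with $G(X,X)=0$. Then the weak limit $\phi$ is smooth, and the defect is carried by a locally finite family of integral lines of $X$. On such a line, with velocity $\ell$, it has energy $4\pi k\gamma_\ell$ for an integer $k\geq1$, and $p=\ell e$, $\sigma=(\ell\otimes\ell)e$.
\end{ppn}
\begin{proof}
The map $\phi$ descends to a weakly harmonic map on $\R^2$ or $\mathbb H^2$, so it is smooth. Let $D$ be the defect.

\emph{Step 1.} Suppose that the $\phi_n$ have energy at most $\eps$ on the time slices of a neighborhood of a point. Let $f_n=\phi_n-\phi$, which tends to zero boundedly almost everywhere. For a cutoff $\chi$ adapted to a small cube $C$, \eqref{current} gives
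$$\int\chi\,dQ[D]=-\lim\int\chi f_n\cdot(j_n^\alpha\times\p_\alpha\phi_n)=-\lim\int\chi f_n\cdot\big((j_n-j)^\alpha\times\p_\alpha f_n\big).$$
Since $j_n-j=\phi_n\times\p f_n+o_{L^2}(1)$, \eqref{dc} bounds this by $C\sqrt\eps\,e[D](\overline C)$. Summing over finer and finer partitions of unity gives $Q[D]\lesssim\sqrt\eps\,e[D]$. As $Q[D]\approx e[D]$, we get $D=0$ near the point if $\eps$ is small.

\emph{Step 2.} The conservation laws, or \eqref{mor} in local form when $X=S$, show that $QX/|X|$ is divergence free, with $|X|$ the Minkowski length. So $Q$ is transported along $X$. Step 1 applies away from the locally finite family of lines that carry large atoms. The stress--energy tensor of $D$ is conserved, because that of $\phi$ is. Testing with vector fields that vanish on a line gives $p=\ell e$ and $\sigma=(\ell\otimes\ell)e$, and the energy on the line is a constant $m\gamma_\ell$.

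\emph{Step 3.} Dilate about a point of the line and make a Lorentz transformation. We may then assume that $e_t=m\delta_0$ and $K=0$. Let $a_n=\chi j_n$, where $\chi\in C_c^\infty(\R^3)$ equals $1$ near $0$. By \eqref{current} and \cite{clms}, the Euclidean divergence and curl satisfy
$$\dv a_n=2\p_t(\chi j_{n,0})+O_{L^2}(1),\qquad \operatorname{curl}a_n=O_{\cl H^1}(1)+O_{L^2}(1),$$
where $\cl H^1$ is the Hardy space. Since $j_{n,0}\to0$ in $L^2_\loc$, it follows that $a_n=g_n+o_{L^2}(1)$ with $g_n$ bounded in $W^{1,1}(\R^3)$.

By the Chebyshev and maximal inequalities there are times $t_n$ near $0$ at which $g_n$ is bounded in $W^{1,1}(\R^2)$, both $a_n-g_n$ and $\chi\p_t\phi_n$ tend to zero in $L^2(\R^2)$, and \eqref{morrey} holds. Extract the profiles $\omega^j$ at these times, and subtract the rescaled currents $\omega^j\times\p\omega^j$ from $g_n(t_n)$. The remainder has gradient bounded in $L^1$. It tends weakly to zero in every frame, hence to zero in $\dot B^{-1}_{\infty,\infty}$. The inequality $\|f\|_{L^2}^2\lesssim\|\nabla f\|_{L^1}\|f\|_{\dot B^{-1}_{\infty,\infty}}$ (see \cite{ledoux}) shows that it tends to zero in $L^2$. As $|j_n|=|\p\phi_n|$, we obtain $m=\sum E(\omega^j)\in4\pi\Z$.
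\end{proof}

\begin{lem}\label{fixed}
If \eqref{morrey} holds, then $R_n\to0$ in $L^2_\loc(B)$.
\end{lem}
\begin{proof}
Proposition \ref{struct} applies at the original scale and in every frame with $\lambda_n\to0$. In each of these, the limit of $\frac12|R_n|^2$ is the slice of the defect minus the energies of the solitons which concentrate at points. It is therefore a sum of atoms with masses in $4\pi\gamma_\ell\Z$. Suppose that there is an atom in $B$ at the original scale. Among discs near it with $\int|R_n|^2=1$, choose one of smallest radius. In the corresponding frame the limit of $|R_n|^2$ is nonzero and has no atom of mass greater than $1$. This is a contradiction.
\end{proof}

\section{Self--similar regions}

In this section we describe the solution at the scale of the light cone, along an arbitrary sequence of times.

\subsection{Self--similar limits}
A limit tensor on $\{t>0\}$ is \emph{conical} if it is supported in $\{r\leq t\}$. Let $m$ be its energy. For $\tau>0$, let $H_\tau(t)$ be the integral on the left of \eqref{mor} with $\zeta=1$. Then $H_\tau$ decreases from $H_\tau(0^+)=m$. Letting $\tau\to0$ shows that $e=p_r$ on the cone $r=t$ and that
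\begin{align}\label{diss}
\cl D(G):=\int_{r<t}(t^2-r^2)^{-3/2}\,dG(S,S)\leq m.
\end{align}
We call a conical tensor \emph{self--similar} if $\cl D(G)=0$.

In that case Proposition \ref{struct} applies inside the cone. The weak limit is a harmonic map on the hyperbolic disc, with Dirichlet energy at most $m$ and constant boundary values. As in \cite{st2}, it is constant by the theorems of Qing \cite{qing} and Lemaire \cite{lemaire}. There are finitely many rays, and on the cone the energy is transported along the generators. Hence
\begin{align}\label{ss}
e_t=\sum_i4\pi k_i\gamma_{\ell_i}\delta_{t\ell_i}+\int_{\Sp^1}\delta_{t\vartheta}\,d\mu(\vartheta),\qquad p=\frac xt\,e,\qquad \sigma=\frac{x\otimes x}{t^2}\,e,
\end{align}
where $\mu$ is a measure on $\Sp^1$, of total mass $|\mu|$. We call $k=\sum k_i$ the \emph{index}.

\begin{ppn}\label{omega}
Let $G$ be a limit tensor of finite energy on $(t_0,\infty)\times\R^2$ or on $(0,t_0)\times\R^2$. Let $\Omega$ be the set of limit points of $G^s$ as $s\to+\infty$, respectively $s\to-\infty$. If all elements of $\Omega$ are conical, then they are all self--similar and have the same index.
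\end{ppn}
\begin{proof}
The set $\Omega$ is compact and dilation invariant. Let $\Sigma_k$ be the set of its self--similar elements of index $k$. On $\Sigma_k$ we have $H_\tau(1)\to4\pi k$ uniformly as $\tau\to0$. So the $\Sigma_k$ are finitely many disjoint compact sets.

Let $F\in\Omega$. By \eqref{diss}, the limit points of $F^s$ as $s\to\pm\infty$ are self--similar. If two of them have indices $k_\pm$, then
\begin{align}\label{drop}
4\pi k_++\cl D(F)\leq4\pi k_-.
\end{align}
To see this, integrate \eqref{mor} over $[t_1,t_2]$ with $\tau=\eta t_1$. Let $t_2\to\infty$ and $t_1\to0$ along the corresponding sequences, and then let $\eta\to0$.

We conclude by a standard argument for Morse decompositions. Let $k$ be minimal with $\Sigma_k\neq\emptyset$, and suppose that $\Omega\neq\Sigma_k$. Choose a closed neighborhood $N$ of $\Sigma_k$ which misses the other $\Sigma_{k'}$ and does not contain $\Omega$. There are $s_n'<s_n$, tending to the relevant end, such that $G^{s_n'}$ approaches $\Sigma_k$, $G^s\in N$ on $[s_n',s_n]$, and $G^{s_n}\to F\in\p N$. Elements of $\Sigma_k$ are fixed by dilations, so $s_n-s_n'\to\infty$. Thus $F^s\in N$ for all $s\leq0$, and $k_-=k$. Since $\cl D(F)>0$, \eqref{drop} gives $k_+<k$, contradicting minimality.
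\end{proof}

\subsection{Energy on the light cone}
We show that the energy $\mu$ stays near the cone forever, however large it is.

\begin{ppn}\label{channel}
Let $R_n\to\infty$, $\rho_n/R_n\to\infty$ and $\delta_n\to0$. Let $\phi_n$ be smooth wave maps on $\{|z|<\rho_n\}\setminus\{r\leq|t|,\ t\leq\delta_n\}$ whose energy on $\{t=0,\ 0<r<\rho_n\}$ tends to zero. If they generate the tensor \eqref{ss} on $\{t>0\}$, then
$$\liminf_{n\to\infty}\int_{|r-R_n|\leq1}e[\phi_n](R_n)\,dx\geq|\mu|.$$
\end{ppn}
\begin{proof}
After extraction, the angular distributions of these energies converge to a measure $\nu$ on $\Sp^1$. Fix a small $\alpha>0$. Let $I$ be an arc of small length $2h$ whose endpoints are not atoms of $\mu$, and suppose that $\mu(I)>0$.

\emph{Step 1.} Make the Lorentz transformation in the direction of the midpoint of $I$ which maps the generators in $I$ to $\{|\theta'|\leq\pi/4\}$. Primes denote the new coordinates, and the Lorentz factor is $\Gamma\approx1/h$. These generators have primed energy $M\leq\mu(I)/\Gamma$. If $h$ is small, independently of the midpoint, then $M$ is below the threshold of Proposition \ref{DJKM} and all the rays in \eqref{ss} cross $\{t'=1\}$ near the point $r'=1$, $\theta'=\pi$.

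Choose $R_n\ll\tilde\rho_n\ll\rho_n$. By finite speed of propagation, the energy on $\{t'=1,\ 1<r'<2\tilde\rho_n\}$ tends to zero. Also $\phi_n$ is asymptotically constant in $L^2_\loc$ on this plane. Let $\eta_n\to0$ slowly. Lemma \ref{cut} gives classical data at $t'=1$ which agree with $\phi_n$ on
$$Y_n=\big(\{r'\geq\cos\alpha,\ |\theta'|\leq\pi/4\}\cup\{r'\geq1+\eta_n\}\big)\cap\{r'\leq\tilde\rho_n\}$$
and have energy $o(1)$ elsewhere. Let $\psi_n$ be the corresponding global solutions. For large $n$ they satisfy the hypotheses of Proposition \ref{DJKM} in the primed coordinates. In the original coordinates their energy tends to $\mu(I)$.

\emph{Step 2.} We locate this energy on the plane $t=R_n$. All but $o(1)$ of it lies in $\{t'\geq1,\ r'\leq t'+\eta_n\}$. The part in $\{r'\leq t'-1+\cos\alpha\}$ is at most
$$2\Gamma(1-\cos\alpha)M+o(1)\leq\alpha^2\mu(I)+o(1),$$
by Proposition \ref{DJKM} and because $2\Gamma\p_{t'}-\p_t$ is future causal.

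The past of any remaining point, with primed direction $\vartheta'$, meets $\{t'=1\}$ inside the half--plane $\{x'\cdot\vartheta'>\cos\alpha\}$. Hence the remaining points with $|\theta'|>\pi/4-2\alpha$ carry at most $\mu(I\setminus I_-)+o(1)$, where $I_-$ corresponds to $\{|\theta'|<\pi/4-3\alpha\}$. For the points with $|\theta'|\leq\pi/4-2\alpha$, the past meets $\{t'=1\}$ inside $Y_n$, so $\psi_n=\phi_n$ there. These points have direction in $I$ for large $n$. They also satisfy $|t-r|\leq1$, since $t^2-r^2=t'^2-r'^2$ and $t\geq\Gamma t'$. Therefore
$$\nu(\overline I)\geq\mu(I_-)-\alpha^2\mu(I).$$
This is trivially true if $\mu(I)=0$. The arc $I_-$ is concentric with $I$ and has length at least $2h(1-C\alpha)$. Averaging over the midpoint gives $|\nu|\geq(1-C\alpha-\alpha^2)|\mu|$, and we let $\alpha\to0$.
\end{proof}

\subsection{Blow--up solutions}\label{secblow}
Let $T_+<\infty$. The measures $e_t$ have a weak limit as $t\to T_+$. By Lemma \ref{cut} and the small data theory, $\phi$ extends smoothly across $t=T_+$ except at a finite nonempty set $\cl S$, where this limit has atoms $E_a>0$. Let $(v_0,v_1)$ be the data of the extension at $T_+$. The disc $B(a,T_+-t)$ carries energy at least $E_a$ at time $t$. Consequently
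\begin{align}\label{regular}
\|\p\phi(t)-(v_1,\nabla v_0)\|_{L^2(\R^2\setminus\bigcup_aB(a,T_+-t))}\to0\quad\text{as }t\to T_+.
\end{align}

Move a singular point to the origin and reverse time. By \eqref{regular}, the limit points of $G[\phi]^s$ as $s\to-\infty$ are conical, with energy $E_a$. By Proposition \ref{omega} they have the form \eqref{ss}, with a common index $k_a$.

\begin{lem}\label{nonull}
Each of these limit points has $\mu=0$. In particular $k_a\geq1$.
\end{lem}
\begin{proof}
The data $(v_0,v_1)$ are smooth and of small energy on a small punctured disc. Truncating them on annuli by Lemma \ref{cut}, we extend $\phi$ smoothly to $\{r>|t|\}$ near the origin. Let the limit be generated by $\phi(t_n\,\cdot)$, $t_n\to0$. Choose $\tau_n\to0$ so slowly that $\tau_n/t_n\to\infty$ and the energy of $\phi(\tau_n)$ in $\{|r-\tau_n|\leq t_n\}$ tends to zero. Apply Proposition \ref{channel} with $R_n=\tau_n/t_n$ and $\rho_n=\sqrt{\tau_n}/t_n$.
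\end{proof}

\subsection{Global solutions: extraction of the linear term}\label{secglob}
Let $T_+=\infty$. After a time translation, $\phi$ is defined for $t\geq t_0>0$ and is constant for $r\geq t-1$. We extend it by this constant to $\{r>|t|\}$. By Proposition \ref{omega}, the limit points of $G[\phi]^s$ as $s\to\infty$ have the form \eqref{ss}, with a common index $k$.

\begin{ppn}\label{rad}
There is a finite energy free wave $v_L$ such that, for every $R$,
\begin{align}\label{radeq}
\|\p(\phi-v_L)(t)\|_{L^2(r\geq t-R)}\to0\quad\text{as }t\to\infty.
\end{align}
If $t_n\to\infty$, $\phi(t_n\,\cdot)$ generates \eqref{ss}, and $c\in(0,1)$ exceeds every $|\ell_i|$, then
$$\|\p(\phi-v_L)(t_n)\|_{L^2(r\geq ct_n)}\to0.$$
\end{ppn}
\begin{proof}
\emph{Step 1.} Take one such sequence. At time $t_n$, use Lemma \ref{cut} to remove the rays, keeping $\phi$ on $\{r\geq ct_n\}$ and leaving energy $o(1)$ inside. For small $\eta$ and large $n$ the new solution has $H_{\eta t_n}(t_n)<1$. This quantity decreases, while a soliton contributes at least $4\pi$ to it. So the second alternative of Proposition \ref{ST} holds. The new solution equals $\phi$ for $t\geq t_n$ and $t-r\leq(1-c)t_n$. Hence, for a compactly supported spatial mollifier $\varrho_\delta$ and every $R$,
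\begin{align}\label{equi}
\lim_{\delta\to0}\ \sup_{t\geq t_0}\|\p(\phi-\varrho_\delta*\phi)(t)\|_{L^2(r\geq t-R)}=0.
\end{align}

\emph{Step 2.} Let $V=\{t-r<R+1\}$. The fluxes of the energy and of the Morawetz current with $\tau=0$ through the cones $t-r=\mathrm{const}$ are bounded. Integrating over these cones gives $\int_V(A+t^{1/2}\Lambda)\,dx\,dt<\infty$. Since $|Q|\lesssim A+\Lambda^{1/2}|\p\phi|$, the function $q(t)=\|\mathbf 1_VQ(t)\|_{L^1}$ is at most $q_1+q_2$, with $t^{1/4}q_1\in L^2$ and $q_2\in L^1\cap L^\infty$. Schur's test and the Hardy--Littlewood--Sobolev inequality give
$$\iint|t-t'|^{-1/2}q(t)q(t')\,dt\,dt'<\infty.$$
The kernel of $\varrho_\delta*\varrho_\delta*e^{it|\nabla|}$ is $O_\delta(|t|^{-1/2})$. So the integrals $\int^\infty e^{\pm it|\nabla|}\varrho_\delta*(\mathbf 1_VQ\phi)\,dt$ converge in $L^2$. For small $\delta$, the values of $\varrho_\delta*\phi$ on $\{r\geq t-R\}$ depend only on the source in $V$. Thus $\varrho_\delta*\phi$ is asymptotic to a free wave in that region.

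Finite energy free waves correspond isometrically and bijectively to their radiation fields, which are $L^2$ functions of $(t-r,\theta)$ \cite{fried}. By \eqref{equi}, the fields just obtained converge on $\{t-r\leq R\}$ as $\delta\to0$. The limits are consistent for different $R$, and their norms are controlled by $E(\phi)$. They define $v_L$, and \eqref{radeq} follows.

\emph{Step 3.} By \eqref{radeq} we can choose $R_n\to\infty$ so that $\phi(R_nt_n)$ has energy at most $E(v_L)+o(1)$ in $\{r\geq(R_n-1)t_n\}$. Proposition \ref{channel} gives $|\mu|\leq E(v_L)$. The energy of $\phi(t_n)$ in $\{r\geq ct_n\}$ tends to $|\mu|$. For large $R$, the region $\{r\geq t_n-R\}$ already carries nearly $E(v_L)$, both for $\phi$ and for $v_L$. Together with \eqref{radeq}, this proves the last claim.
\end{proof}

\section{Rigidity}

The goal of this section is the following theorem.

\begin{thm}\label{rigid}
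Let $G$ be a limit tensor on $\R^{1+2}$ with finite energy $m$. Suppose that
\begin{align}\label{rest}
\forall\eta>0,\qquad e_t(\{r>\eta|t|\})\to0\quad\text{as }t\to\pm\infty.
\end{align}
Then $K=0$.
\end{thm}

We fix such a $G$, with $m>0$. As $s\to\infty$, $G^s$ converges to the tensor with $e_t=m\delta_0$, $p=0$ and $\sigma=0$. Statements made for $t>0$ are also used for $t<0$, by time reflection.

\subsection{Two estimates away from the axis}
The first estimate propagates smallness towards the axis. It is proved in Appendix A.

\begin{lem}\label{doub}
Let $X=\p_t$ or $X=S$, and $0<\eta<1/4$. For all sufficiently large $s$,
\begin{multline*}
e[G^s](\{1\leq t\leq2,\ \eta t\leq r\leq t/4\})\\
\lesssim_\eta e[G^s](\{\tfrac12\leq t\leq3,\ t/4\leq r\leq t/2\})+G^s(X,X)(\{\tfrac12\leq t\leq3,\ r\leq t/2\}).
\end{multline*}
\end{lem}

Radiation emitted at smaller scales accumulates near the light cone, where it may dominate the energy. We therefore use the weaker density
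$$\fm=e-\operatorname{sgn}(t)p_r+\frac{|u|}{|z|}\,e,\qquad u=|t|-r,$$
which is comparable to $e$ away from the cone $u=0$. The second estimate, proved in Appendix B, says that the nonlinear terms are negligible even compared with $\fm$.

\begin{lem}\label{cone}
Let $V_R=\{|t|<R,\ R^{-1}<r<R\}$, $R\geq2$. Let $\phi$ be a smooth wave map on $V_{2R}$ with energy at most $\eps\ll1$ on each time slice. Let $M=\int_{V_{2R}}\fm$, and let $c$ be the mean of $\phi$ over a fixed small ball centered on $\{t=0,\ r=1\}$. Then, with constants depending on $R$,
\begin{enumerate}
\item $\int_{V_R}|\phi-c|^2\lesssim M$, and $\int_{V_R\cap\{|u|<\eta\}}|\phi-c|^2\lesssim M\eta\log(2/\eta)$ for $0<\eta<1$;
\item $\int_{V_R}|Q|\lesssim\sqrt{\eps M}$;
\item for each $\chi\in C_c^\infty(V_R)$, $\int\chi\,Q\,(\phi-c)\cdot\phi=o(M)$ as $\eps\to0$, uniformly in $\phi$.
\end{enumerate}
\end{lem}

\subsection{Linearization of the tail}
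Let $X=\p_t$ or $X=S$. Inside the forward cone we use coordinates $(s,y)$ in which $X=\p_s$. These are $(t,x)$ in the first case. In the second case $e^s=\sqrt{t^2-r^2}$ and $y=e^{-s}z\in\mathbb H^2$. The wave equation becomes $w_{ss}+\iota w_s=\Delta_yw$, with $\iota=0$ and $\iota=1$ respectively.

\begin{lem}\label{tail}
Let $\nu_n$ be finite positive measures on $\R$ with compact supports tending to $+\infty$, and let $\bar G_n=\int G^s\,d\nu_n(s)$. Assume that $\fm[\bar G_n]$ is bounded on compact subsets of $\{r\geq|t|/4\}\setminus\{0\}$, and $\bar G_n(X,X)$ on compact subsets of $\{r\leq|t|/2\}\setminus\{0\}$. After extraction there is $w\in L^2_\loc(\{r>0\};\ell^2)$ with $\Box w=0$ such that the following hold.
\begin{enumerate}
\item Away from the axis and the cone, $\bar G_n\rightharpoonup\bar G=G[w]+D$, where $D\geq0$, $Q[D]=0$, and both terms satisfy the conservation laws. This remains true across the cone if $e[\bar G_n]$ is locally bounded there. In any case the components $\Lambda$ and $A$ decompose in this way across the cone, and those of $D$ satisfy \eqref{Lid} with $Q=0$.
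\item For $t\neq0$, $\psi=Xw$ extends across the axis as an $L^2_\loc$ solution of $\Box\psi=0$. If $\zeta(y)$ is a cutoff equal to $1$ near $y=0$, then, as long as its support lies in $\{r<t/2\}$,
\begin{align}\label{mono}
(\p_s+\iota)\int\zeta\psi\,dy=\int w\,\Delta\zeta\,dy.
\end{align}
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{doub}, $\fm[\bar G_n]$ is bounded on compact subsets of $\{r>0\}$. For each $n$ choose a smooth wave map $\phi_n$ from a sequence generating $G$. We take it so far out in the sequence that replacing $G^s$ by $G[\phi_n^s]$, for $s$ within distance $n$ of the support of $\nu_n$, changes all normalized quantities below by $o(1)$. On compact subsets of $\{r>0\}$, the energies of the slices of $\phi_n^s$ tend to zero uniformly for $s$ in the support of $\nu_n$. With $c_{n,s}$ as in Lemma \ref{cone}, define
$$\Phi_n(z)=\big(\phi_n^s(z)-c_{n,s}\big)_s\in L^2(\nu_n;\R^3).$$
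By Lemma \ref{cone}, $\Phi_n$ is bounded in $L^2_\loc$, its $L^2$ mass does not concentrate at the cone, and $\Box\Phi_n\to0$ in distributions. It is bounded in $H^1_\loc$ away from the cone.

Let $(f_k)$ be a dense sequence of test functions. By Gram--Schmidt, embed $L^2(\nu_n;\R^3)$ isometrically in $\ell^2$ so that $\int f_k\Phi_n$ lies in the span of the first $k$ basis vectors. After extraction all these integrals converge strongly. Poincar\'e's inequality then gives $\Phi_n\to w$ strongly in $L^2_\loc$.

By \eqref{lag} and Lemma \ref{cone}(3), $Q[\bar G_n]\to\frac12\Box|w|^2$ in distributions on $\{r>0\}$. This limit equals $Q[w]$ wherever $w\in H^1_\loc$. Across the cone, $w$ satisfies \eqref{Lid} with $Q=\frac12\Box|w|^2$, as one sees by mollifying in $t$. Subtracting this from the limit of the identities for $\bar G_n$ proves (1).

The currents $J_n=(j[\phi_n^s]\times c_{n,s})_s$ are conserved across the axis, and $J_n(X)$ is bounded in $L^2$ there. Since $\p\phi=j\times\phi$, we have $J_n\rightharpoonup\p w$ away from the axis and the cone. Test the conservation law with $\chi(s)\zeta(y)$, whose Minkowski gradient is parallel to $X$ near the axis. The limit is \eqref{mono}.

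Differentiating \eqref{mono} in $s$ shows that $\Box\psi$ annihilates the functions $\chi(s)\zeta(y)$. It also annihilates every test function $f$ which vanishes on the axis. Indeed, if $f$ is cut off to $\{|y|\lesssim\delta\}$, its d'Alembertian stays bounded in $L^2$ as $\delta\to0$, and $\psi\in L^2_\loc$. This proves (2).
\end{proof}

\subsection{A Morawetz bound}
Define the bounded functions
$$b(s)=\fm[G^s](\{1\leq|z|\leq2,\ r\geq|t|/4\}),\qquad d(s)=G^s(S,S)(\{1\leq|z|\leq2,\ r\leq|t|/2\}),$$
and measure the tail by
$$\cl N(s)=\int_\R\min\{1,e^{2(s'-s)}\}\,b(s')\,ds'\in[0,\infty].$$
Finite speed of propagation gives
\begin{align}\label{slice}
e_0(\{e^s\leq r\leq e^{s+1}\})\lesssim\int_{s-2}^{s+2}b.
\end{align}
Integrating the energy identity from $t$ to $\infty$ with a cutoff in $r/t$, and using \eqref{rest}, gives
\begin{align}\label{ext}
e_t(\{r\geq|t|/2\})\lesssim\cl N(\log|t|).
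\end{align}

Fix a smooth nonincreasing $\zeta$ with $\zeta=1$ on $[0,0.3]$ and $\zeta=0$ on $[0.4,\infty)$. Let $H^+_\tau(t)$ be the integral on the left of \eqref{mor} for $G$, and let $H^-_\tau(t)$ be the same integral for its time reflection. By \eqref{rest}, $H^\pm_\tau(t)\to m$ as $t\to\infty$. At $t=0$ the momentum terms cancel:
\begin{align}\label{initial}
H_\tau^+(0)+H_\tau^-(0)=2\int\zeta\gamma\,de_0\leq2m-2e_0(\{r\geq\tau\})+\frac C{\tau^2}\int_{r<\tau}r^2\,de_0.
\end{align}
Since $\zeta'\leq0$, the cutoff term in \eqref{mor} is at most
\begin{align}\label{cutterm}
\frac C{t+\tau}\int_{0.3\leq\beta\leq0.4}\Lambda,\qquad\text{and }\Lambda\leq2\fm.
\end{align}

\begin{lem}\label{kin}
For all $T>0$, $\ T^{-1}K(\{|t|<T\})\lesssim\cl N(\log T)$.
\end{lem}
\begin{proof}
Take $\tau=8T$ and $\tau=16T$. By \eqref{slice}, \eqref{initial} and \eqref{cutterm}, the total dissipation in both time directions is $O(\cl N(\log T))$. On $\{0<t<T,\ r<2T\}$ both cutoffs equal $1$, and the two fields $(t+\tau)\p_t+x\cdot\nabla$ differ by $8T\p_t$. This controls $K$ there. The region $r\geq2T$ is controlled by $e_0(\{r\geq T\})$.
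\end{proof}

It therefore suffices to prove that $\liminf_{s\to\infty}e^s\cl N(s)=0$.

\subsection{Exclusion of slowly decaying tails}

\begin{ppn}\label{slow}
There is $\delta\in(0,1)$ such that $\cl N(s)\lesssim e^{-2\delta s}$ for $s\geq0$.
\end{ppn}
\begin{proof}
Suppose not. Then $\cl T(s)=\int_s^\infty(b+d)$ is either infinite or not $O(e^{-\delta s})$ for any $\delta>0$. We divide the proof into five steps.

\emph{Step 1: Choice of scales.} We claim that there are $s_n\to\infty$ and $s_n'>s_n$ such that, with $\tau_n=e^{s_n}$ and $B_n=\int_{s_n}^{s_n'}(b+d)$:
\begin{enumerate}
\item[(a)] for each $L$, the integrals of $b+d$ over $[s_n-L,s_n+L]$ and $[s_n'-L,s_n'+L]$ are $o(B_n)$;
\item[(b)] $\tau_n^{-2}\int_{r<\tau_n}r^2\,de_0=o(B_n)$, and $T^{-1}K(\{|t|<T\})\lesssim B_n$ for $T\geq\tau_n$;
\item[(c)] at $t=e^{s_n'}$, the quantities $H^\pm_{\tau_n}(t)$ and $\int\zeta(r/t)\,de_{\pm t}$ are $m+o(B_n)$.
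\end{enumerate}
If $\cl T=\infty$, take $s_n=n$ and $s_n'$ so large that $B_n\to\infty$. Otherwise $e^{s/n}\cl T(s)$ is unbounded, so there is $\bar s_n\geq n$ with
$$\cl T(s)\leq e^{(\bar s_n-s)/n}\cl T(\bar s_n)\quad\text{for }0\leq s\leq\bar s_n.$$
Put $s_n=\bar s_n-\sqrt n$. Then $\cl T(s_n+L)/\cl T(s_n)\to1$ for each $L\in\R$. Taking $s_n'$ large gives $B_n\sim\cl T(s_n)$, (a) and (c). The displayed bound, (a), \eqref{slice} and Lemma \ref{kin} give (b).

Apply Lemma \ref{tail} with $X=S$ and $d\nu_n=B_n^{-1}\mathbf 1_{[s_n,s_n']}ds$. Dilating a test function amounts to shifting $s$. By (a) and Lemma \ref{doub}, the limit measures are therefore dilation invariant. So is $G[w]$, since $\langle\int f\,\p w,\int f'\p w\rangle$ is the limit of the same expression for $\Phi_n$.

\emph{Step 2: Two inequalities.} From now on $\beta=r/t$. Under $(t,x)\mapsto(t,\beta)$, each density of a dilation invariant tensor pushes forward to $dt$ times a measure in $\beta$, which we denote by the same letter. Define the fluxes
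$$\cl E=p_r-\beta e,\qquad \cl P=\sigma_{rr}-\beta p_r.$$
By \eqref{mult}, on $0<\beta<1$,
\begin{align}\label{ode}
\cl E'=0,\qquad \cl P'=\sigma_{\theta\theta}/\beta.
\end{align}
The right side of \eqref{mor} with $\tau=0$ equals $h/t$, where
$$h=-\int\zeta\gamma^3|\phi_t+\beta\phi_r|^2+\int\zeta'\gamma(\cl E-\beta\cl P).$$
Let $h^\pm$ be the values of $h$ for the limit of $\bar G_n$ in the two time directions, including any dissipation on the axis. Let $a$ be the energy of $\bar G$ at $t=0$ per unit of $\log r$. We claim that
\begin{align}\label{two}
h^++h^-\geq2a,\qquad \cl E[\bar G]\leq0.
\end{align}

For the second inequality, note that by (c) the quantity $\int\zeta(r/t)\,de_t$ increases by at least $-o(B_n)$ between $\tau_n$ and $e^{s_n'}$. Divide by $B_n$ and pass to the limit.

For the first, observe that $e_0(\{r\geq\tau_n\})\geq(a-o(1))B_n$. By \eqref{initial}, (b) and (c), the increments of $H_{\tau_n}^\pm$ over $[0,e^{s_n'}]$ add up to at least $(2a-o(1))B_n$. Fix a large $L$. Over $[0,L\tau_n]$ the increments are at most $o(B_n)$, by \eqref{cutterm} and (a). For $t\geq L\tau_n$ we replace $\tau_n$ by $0$ on the right of \eqref{mor}. This changes the cutoff term by $O(B_n/L)$. For the dissipation we use
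$$|S\phi+\tau_n\phi_t|^2\geq(1-L^{-1})|S\phi|^2-L\tau_n^2|\phi_t|^2,\qquad \int_{t>L\tau_n}L\tau_n^2t^{-3}\,dK\lesssim B_n/L,$$
where the last bound follows from (b). So the increments are at most $(h^\pm+O(1/L)+o(1))B_n$. This proves \eqref{two}.

We can write $h^\pm=h^\pm[w]+h^\pm[D]-d_0^\pm$, where $d_0^\pm\geq0$ is the dissipation carried by the axis.

\emph{Step 3: The linear wave does not contribute.} In the coordinates $(s,y)$,
$$h[w]=-\int\zeta|\psi|^2\,dy-\int\psi\cdot(\nabla\zeta\cdot\nabla w)\,dy,$$
and this does not depend on $s$. Take a bump function $\chi(s)$ with integral $1$, and let $\bar w=\int\chi w\,ds$ and $v=w-\bar w$. Since $v_s=\psi$, the function $v$ is in $L^2_\loc$ up to the axis. By Lemma \ref{tail}(2),
$$v_{ss}+v_s-\Delta v=f(y):=\int(\chi-\chi')\psi\,ds\in L^2_\loc$$
across the axis. Hence $\nabla v\in L^2_\loc$, and the energy identity for $v$ gives
$$h[w]=\frac d{ds}\Big[\int\tfrac12\zeta\big(|\psi|^2+|\nabla v|^2\big)\,dy-\int(\zeta f+\nabla\zeta\cdot\nabla\bar w)\cdot v\,dy\Big].$$
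By \eqref{mono}, the bracket does not change when a constant is added to $v$. By dilation invariance, on unit intervals of $s$ we have uniform $L^2$ bounds for $\psi$ on $\{\beta<1/2\}$ and for $\nabla v$ on $\{1/4<\beta<1/2\}$. Subtract from $v$ its mean over the latter region. The Caccioppoli and Poincar\'e inequalities then bound $v$ and $\nabla v$ in $L^2$ on $\{\beta\leq0.4\}$, uniformly. So the bracket has bounded averages and constant derivative. Thus $h^\pm[w]=0$.

\emph{Step 4: The defect.} In this step all densities are those of $D$. Since $Q=0$, we have $K=e$ and $\sigma_{\theta\theta}=A\geq0$. By \eqref{ode}, $\cl E$ is constant and $\cl P$ is nondecreasing on $(0,1)$. Positivity of $D$ gives $p_r^2\leq e\,\sigma_{rr}$ for the absolutely continuous parts. For almost every $\beta$ we thus have
$$\cl E^2\leq e\,(\cl P-\beta\cl E),\qquad (1-\beta^2)e=A+\cl P+\beta\cl E.$$
It follows that $\cl P\geq\beta\cl E$, so $\cl P(0^+)\geq0$ and $A/\beta$ is integrable near $0$. Along a sequence $\beta\to0$ on which $A\to0$ we get $e\to\cl P(0^+)$, and hence $\cl P(0^+)\geq|\cl E|$. Applying \eqref{mor} with the cutoff $\zeta(\beta)-\zeta(\beta/\eta)$ and letting $\eta\to0$ gives
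$$h[D]=-\cl E.$$

The quantity $\cl L=\cl P-\cl E=\frac12((1+\beta)\Lambda-(1-\beta)A)$ is defined for all $\beta>0$. By \eqref{Lid} it satisfies $\cl L'=A/\beta$, also across $\beta=1$. Let $a_D\leq a$ and $p_D$ be the energy and radial momentum of $D$ at $t=0$ per unit of $\log r$. Integrate \eqref{Lid} over $t>0$ with the multiplier $\chi(\log|z|)g(\beta)$, where $g$ increases from $0$ to $1$ on a compact subinterval of $(0,\infty)$. The terms containing $\chi'$ vanish by dilation invariance. We obtain $a_D-p_D=\int g'\cl L+\int gA/\beta$. Time reflection changes the sign of $p_D$, so in the two time directions
$$0\leq|\cl E^\pm|-\cl E^\pm\leq\cl L^\pm\leq a_D\mp p_D.$$
Combining this with \eqref{two} and Step 3,
$$2a\leq-\cl E^+-\cl E^--d_0^+-d_0^-\leq a_D-d_0^+-d_0^-\leq a.$$
Therefore $a=d_0^\pm=0$. Then $\cl L^\pm=0$ and $\cl E^\pm\geq0$, and the same line forces $\cl E^\pm=0$. So $A=\Lambda=0$ everywhere. For $\beta<1$ we get $(1-\beta)e=\cl E=0$. Finally, $a=0$ implies $\bar G=0$ on $\{r>|t|\}$. Hence $D=0$ away from the cone.

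\emph{Step 5: Conclusion.} After subtracting a constant, $w=0$ on $\{r>|t|\}$. The density $\fm$ controls $|Sw|^2$ near the cone, and $|\psi|^2$ is homogeneous of degree zero. So $\psi\mathbf 1_{t>0}$ solves the wave equation away from the origin, and its $L^2$ norm on $\{|z|<\eta\}$ is $O(\eta^{3/2})$. The origin is thus removable, and $\psi=0$ by uniqueness.

Now $w=\sum_qw_q(\beta)e^{iq\theta}$, where
$$\big((1-\beta^2)w_q'\big)'+\beta^{-1}w_q'-q^2\beta^{-2}w_q=0$$
in distributions on $(0,\infty)$, and $w_q=0$ for $\beta>1$. Put $\beta=1/\cosh\xi$. For $\beta<1$, $w_q$ is a combination of $\cosh q\xi$ and $\sinh q\xi$, or of $1$ and $\xi$ if $q=0$. A jump at $\beta=1$ would produce a Dirac mass in the term $\beta^{-1}w_q'$ and in no other term. Hence $w_q=c_q\sinh q\xi$ and $w_0=c_0\xi$. Then
$$\cl E[\bar G]=\frac12\int_0^{2\pi}|w_\xi|^2-|w_\theta|^2\,d\theta=\pi|c_0|^2+\pi\sum_qq^2|c_q|^2,$$
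and \eqref{two} gives $w=0$.

We have shown that $\bar G_n(S,S)\to0$ locally inside the cone, that $\Lambda[\bar G_n]$ and $A[\bar G_n]$ tend to zero near the cone, and that $e[\bar G_n]\to0$ away from the axis and the cone. It remains to consider the limit of $|u|e[\bar G_n]$ on the cone. By \eqref{mult}, with $f=0$ and $g$ equal to $|u|$ times a cutoff near $\beta=1$, its mass at time $t$ is constant. By dilation invariance this mass is proportional to $t$, so it is zero. Thus the quantity $b(0)+d(0)$, computed for $\bar G_n$, tends to zero. But it equals $1$ by the definition of $B_n$.
\end{proof}

\subsection{Exclusion of power tails}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Lemma \ref{kin}, it is enough to rule out $\liminf_{s\to\infty}e^s\cl N(s)>0$. Suppose that this holds. By Proposition \ref{slow}, $\cl N(s)\min\{e^{3s/2},ne^{\delta s}\}$ attains its maximum at some $s_n$, and $s_n\to\infty$. Then
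\begin{align}\label{peak}
\frac{\cl N(s_n+\log T)}{\cl N(s_n)}\leq N(T):=\max\{T^{-3/2},T^{-\delta}\}\qquad\text{for all }T>0.
\end{align}
By Lemma \ref{kin}, we can apply Lemma \ref{tail} with $X=\p_t$ and $\bar G_n=G^{s_n}/\cl N(s_n)$. By \eqref{ext}, the energy is bounded across the cone. The limit satisfies
$$T^{-1}K[\bar G](\{|t|<T\})\lesssim N(T),\qquad e_0[\bar G](\{T<r<2T\})\lesssim N(T).$$

On $\{t>0\}$, $w_t$ is a free wave with $T^{-1}\int_0^T\|w_t\|_{L^2}^2\,dt\to0$. Its Fourier transform is $c_+e^{it|\xi|}+c_-e^{-it|\xi|}$, so Fatou's lemma gives $w_t=0$. The same holds for $t<0$. Thus $w$ is harmonic on $\R^2\setminus\{0\}$. A nonzero term in the Laurent expansion of its gradient has energy $cT^{2q}$ on $\{T<r<2T\}$, with $q\in\Z$. Our bound forces $q\geq0$ as $T\to0$ and $q<0$ as $T\to\infty$. Hence $w$ is constant.

For the defect we have $e=K=\sigma_{rr}+\sigma_{\theta\theta}$, and both terms are nonnegative. Fix $r_0>0$. Use \eqref{mult} with $g=0$ and a bounded $f(r)$ which vanishes for $r\leq r_0$ and has $0<f'\leq1$ for $r>r_0$. Then $\int fp_r$ is nondecreasing in $t$. By the bound on $K$, it tends to zero along sequences $t\to\pm\infty$. So its derivative vanishes, and $D=0$ for $r>r_0$.

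We conclude that $\int_{s_n-L}^{s_n+L}b=o(\cl N(s_n))$ for each $L$. By \eqref{peak}, the remaining scales contribute at most $(e^{-\delta L}+e^{-L/2})\cl N(s_n)$ to $\cl N(s_n)$. For large $L$ this is a contradiction.
\end{proof}

\section{Expansion as a sum of solitons}

\begin{proof}[Proof of Theorem \ref{thm3}]
We show that for each compact $U'\subset U$ and small $\rho_0>0$,
\begin{align}\label{goal}
\sup_{z\in U',\ 0<\rho\leq\rho_0}\ \frac1\rho\int_{C_\rho(z)}|(\p_t+\ell\cdot\nabla)\phi_n|^2\to0.
\end{align}
The theorem then follows from Lemma \ref{fixed}, applied on a slightly larger disc. The assertion \eqref{goal} is Lorentz invariant, so we may assume that $\ell=0$.

Suppose that it fails. Then there are $z_n\in U'$ such that the continuous functions $\kappa_n(\rho)=\rho^{-1}\int_{C_\rho(z_n)}|\p_t\phi_n|^2$ have supremum greater than some $\eps_0>0$. They tend to zero uniformly for $\rho$ bounded away from $0$. Let $\eps_0>\eps_i\downarrow0$, and let $\rho_{i,n}$ be the largest $\rho\leq\rho_0$ with $\kappa_n(\rho)=\eps_i$. Then $\rho_{i,n}\to0$ as $n\to\infty$, and $\rho_{i,n}$ increases with $i$. After a diagonal extraction, $\phi_n(z_n+\rho_{i,n}\,\cdot)$ generates a limit tensor $G_i$ on $\R^{1+2}$ with
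\begin{align}\label{burst}
K[G_i]\big(\overline{C_1(0)}\big)\geq\eps_i,\qquad K[G_i](C_\rho(0))\leq\eps_i\rho\quad\text{for }\rho\geq1.
\end{align}
The total energies $m_i$ of the $G_i$ are bounded and nondecreasing in $i$.

By finite speed of propagation, the limit points of $G_i^s$ as $s\to\infty$ are conical in both time directions and have energy $m_i$. By Proposition \ref{omega} they have the form \eqref{ss}. For such a limit, of index $k$, the inequality $\gamma_\ell-1\leq\gamma_\ell|\ell|^2$ and \eqref{burst} give
\begin{align}\label{excess}
0\leq m_i-4\pi k=\sum_l4\pi k_l(\gamma_{\ell_l}-1)+|\mu|\leq\sum_l4\pi k_l\gamma_{\ell_l}|\ell_l|^2+|\mu|\leq\eps_i.
\end{align}
So $m_i$ increases to a multiple of $4\pi$, while lying at most $\eps_i$ above a multiple of $4\pi$. Hence $m_i\in4\pi\Z$ for large $i$. For such $i$, \eqref{excess} shows that every limit point has $\mu=0$ and all $\ell_l=0$. This says that $G_i$ satisfies \eqref{rest}. Theorem \ref{rigid} gives $K[G_i]=0$, which contradicts \eqref{burst}.
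\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
We use the coordinates of Section \ref{secblow}, at one singular point at a time, or those of Section \ref{secglob}. Let $t_n$ be the given sequence. After extraction, $\phi_n=\phi(t_n\,\cdot)$ generates a tensor \eqref{ss}, whose index does not depend on the sequence.

Near the point $(1,\ell_i)$, this tensor is carried by a ray on which $S$ is parallel to $\p_t+\ell_i\cdot\nabla$. Theorem \ref{thm3} therefore writes $\p\phi_n(1)$ near $\ell_i$ as a sum of solitons of velocity $\ell_i$, up to $o(1)$ in $L^2$. Their centers tend to $\ell_i$ and their scales tend to zero. Comparing energies shows that their absolute degrees add up to $k_i$.

Away from the $\ell_i$ and the unit circle, $\p\phi_n(1)\to0$ in $L^2_\loc$. In the blow--up case the rest of the plane is covered by Lemma \ref{nonull} and \eqref{regular}. In the global case it is covered by Proposition \ref{rad}, since $v_L(t_n)$ has vanishing energy in $\{r\leq ct_n\}$. Undoing the changes of variables gives the two theorems.
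\end{proof}

\appendix

\section{}

In this appendix we prove Lemma \ref{doub}. Suppose that it fails along $s_n\to\infty$. Let $\delta_n^2\to0$ be the left side, so that the right side is $o(\delta_n^2)$. Approximate $G^{s_n}$ by smooth wave maps $\phi_n$, with errors $o(\delta_n^2)$. Their energy concentrates on the axis. By finite speed of propagation, $\phi_n(t)$ has energy $\gtrsim\delta_n^2$ in $\{\eta t/4\leq r\leq0.3t\}$ for all $t$ in an interval of length $\approx\eta$. By the Chebyshev and maximal inequalities, this interval contains a time $t_n$ with
\begin{align}\label{good}
\int_{0.26\leq r/t_n\leq0.45}|\p\phi_n(t_n)|^2+\sup_{\rho<1/10}\frac1\rho\int_{|t-t_n|<\rho}\int_{r\leq0.49t}|X\phi_n|^2=o(\delta_n^2).
\end{align}
We have $|\p_t\phi_n|\lesssim|X\phi_n|+r|\nabla\phi_n|$, and $r\nabla\phi_n\to0$ in $L^2$ uniformly in time. So \eqref{morrey} holds at $t_n$ with $\ell=0$. By Lemma \ref{fixed}, $\p\phi_n(t_n)$ is, up to $o(1)$, a sum of $J\geq1$ harmonic maps $\omega^j$ with frames $(x_{j,n},\lambda_{j,n})\to(0,0)$.

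Let $N_0>1+\max_j|\deg\omega^j|$ be an integer, and let $N=N_0+1/(J+1)$. Define
$$\rho_j(x)=|x-x_{j,n}|+\lambda_{j,n},\qquad \rho=\min_j\rho_j,\qquad W=\prod_j\rho_j^N,$$
$$g(x)=\rho(x)^{-1}\|\p\phi_n(t_n)\|_{L^2(B(x,\rho(x)/10))}.$$
Let $x_n$ maximize $Wg$ on $\{r\leq0.3t_n\}$. Put $r_n=\rho(x_n)$ and $\eps_n=r_ng(x_n)$. The maximum is $\gtrsim\delta_n$ and $W\lesssim\rho$, so $\eps_n\gtrsim\delta_n$. We distinguish three cases.

\emph{Case 1: $r_n\gtrsim1$.} Then $\eps_n\to0$. By maximality and \eqref{good}, $\p\phi_n(t_n)=O(\eps_n)$ locally in $L^2$ on $\{0<r<0.45t_n\}$. By Lemma \ref{lin}, $\p\phi_n(t_n)/\eps_n$ has a nonzero strong limit there. The equations $\Box w=Xw=0$ reduce to an elliptic equation with analytic coefficients, so the limit is real analytic. By \eqref{good} it vanishes on an annulus. This is a contradiction.

In the remaining cases $r_n\to0$, and hence $x_n\to0$. Rescale by $x=x_n+r_ny$. Let $\cl J\neq\emptyset$ be the set of $j$ for which $\rho_j(x_n)/r_n$ stays bounded. For $j\in\cl J$, let $y_j$ and $l_j$ be the limits of the rescaled center and scale. By maximality, the rescaled function $g/\eps_n$ is asymptotically at most
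\begin{align}\label{prod}
C\prod_{j\in\cl J}(|y-y_j|+l_j)^{-N}.
\end{align}

\emph{Case 2: some $l_j>0$.} The weak limit in this frame is a translate and dilate of $\omega^j$. Its gradient is $\gtrsim|y|^{-1-|\deg\omega^j|}$ at infinity. Since $\eps_n$ is bounded, this contradicts \eqref{prod}.

\emph{Case 3: all $l_j=0$.} The decomposition into harmonic maps shows that $\eps_n\to0$. By \eqref{good}, \eqref{prod} and Lemma \ref{lin}, the normalized gradients have a nonzero strong limit on $\R^2\setminus\{y_j\}$, which is locally the gradient of a harmonic function $w$. Identify $\R^2$ with $\mathbb C$, and let $f$ be the complex derivative of $w$. It is holomorphic and bounded by \eqref{prod}. At a point where $q\leq J$ of the $y_j$ coincide, its pole has order at most $\lfloor qN\rfloor=qN_0$. So $f\prod_{j\in\cl J}(y-y_j)^{N_0}$ is entire and tends to zero at infinity. Hence $f=0$, a contradiction. \qed

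\section{}

In this appendix we prove Lemma \ref{cone}. We describe the argument near the forward cone. Note that $M\lesssim\eps$, and that $M$ controls the integrals of $\Lambda$, $A$ and $|u||\p\phi|^2$. Part (2) follows from $|Q|\lesssim A+\Lambda^{1/2}|\p\phi|$.

\emph{Step 1: Proof of (1).} Use Poincar\'e's inequality away from the cone, and the Cauchy--Schwarz inequality in $u$ near it. On each side of the cone we find a constant $c'$ with $\int|\phi-c'|^2\lesssim M$ on that side, and $\int|\phi-c'|^2\lesssim M\log(2/|u|)$ on each level set of $u$ with $|u|<1$. On the outer side we may take $c'=c$. To compare the two constants, test $\Box\phi=-Q\phi$ against a function $\chi$ with $\int_{r<t}\Box\chi\neq0$. By (2), this gives $|c'-c|\lesssim\sqrt M$.

\emph{Step 2: Fluxes.} Let $\chi_1\geq0$ be a cutoff equal to $1$ on a neighborhood of the part of the cone in $\overline{V_R}$. Let $F(u)$ be the integral of $\chi_1\Lambda$ over a level set of $u$. Apply \eqref{Lid} with $g$ equal to $\chi_1$ times the indicator function of the side of this level set which does not contain the cone. We get
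$$F(u_0)\lesssim M+\int_{|u|>|u_0|}\chi_1\Lambda^{1/2}|\p\phi|.$$
In particular $F\lesssim\sqrt M$. The Cauchy--Schwarz inequality with weight $|u|$ bounds the last integral by a constant times $(M\log(2/|u_0|)\sup_{|u|\geq|u_0|}F)^{1/2}$. Absorbing the supremum gives
\begin{align}\label{flux}
F(u)\lesssim\min\{\sqrt M,\ M\log(2/|u|)\}.
\end{align}
By the energy identity, the integral of $A$ over each level set of $u$ is $O(\eps)$.

\emph{Step 3: Proof of (3).} Fix a small $\eta>0$, and split $\chi$ by a smooth dyadic partition in $|u|$. By \eqref{dc} and (1), the part $|u|\gtrsim\eta$ contributes $O_\eta(\sqrt\eps M)$. By Step 2, the part $|u|\lesssim M^{3/2}$ contributes at most a constant times
$$M^{3/2}\eps+\big(M^{3/2}\sqrt M\big)^{1/2}\sqrt\eps\lesssim\sqrt\eps M.$$

It remains to treat the layers $|u|\approx\lambda^2$ with $M^{3/2}\leq\lambda^2\leq\eta$. Split such a layer into cells $C$ of angular width $\lambda$, with cutoffs $\chi_C$. In the coordinates $y=(t,u/\lambda^2,\theta/\lambda)$ the cells have unit size, $dx\,dt=r\lambda^3dy$, and
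$$|\p_y\phi|^2\approx\Lambda+\lambda^4|\phi_r|^2+\lambda^2A.$$
The field $\tilde J^a=\lambda^2r\,j^\alpha\p_\alpha y^a$ is divergence free in $y$ and satisfies $|\tilde J|\lesssim|\p_y\phi|$. Moreover $-Q\phi\,dx\,dt=\lambda\,\tilde J^a\times\p_a\phi\,dy$. Let $E_C=\int_C|\p_y\phi|^2dy$. By \eqref{flux} and (1),
\begin{align}\label{cells}
\lambda\sum_C\big(E_C+|\phi_C-c|^2\big)\lesssim M\log(2/\lambda).
\end{align}

To estimate $[\phi]_C$ in the coordinates $y$, integrate $|\phi_r|^2$ over time slices, and $\Lambda$ and $A$ over level sets of $u$. Since $M\leq\lambda^{4/3}$, this gives
$$[\phi]_C^2\lesssim\lambda+\lambda^{-1}M\log(2/\lambda)\lesssim\lambda^{1/4}.$$
Write $\phi-c=(\phi-\phi_C)+(\phi_C-c)$. For the first term we use \eqref{dc}. For the second we integrate by parts, moving the derivative from $\phi-\phi_C$ onto $\chi_C$. We obtain
$$\Big|\int\chi_C\,(\phi-c)\cdot(\tilde J^a\times\p_a\phi)\,dy\Big|\lesssim[\phi]_C\big(E_C+|\phi_C-c|E_C^{1/2}\big).$$
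By \eqref{cells}, the layer contributes $O(\lambda^{1/8}\log(2/\lambda)M)$. The sum over the layers is $O(\eta^{1/20}M)$. Letting $\eps\to0$ and then $\eta\to0$ proves (3). \qed

\end{document}
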